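\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\sech{sech}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Counting bouncing ball modes]{Counting bouncing ball modes in the stadium, and threshold estimates on the half stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adiabatic theory assigns a bouncing ball mode of the Bunimovich stadium to each pair of quantum numbers $(m,n)$ with $m\lesssim n^{1/2}$, and so predicts about $E^{3/4}$ modes below energy $E$. We show that the transition occurs instead at $m\sim n^{1/4}$. For almost every stadium, the number of pairs with $m\le c_0n^{1/2}$ which are realized by an eigenfunction, within a bounded number of mean level spacings of the predicted energy, is $E^{5/8+o(1)}$. As a corollary, the quantum variance decays no faster than $E^{-3/8-o(1)}$.

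The main tool is a pair of estimates at the thresholds of a waveguide with a semicircular cap, uniform at high energy.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Bouncing ball modes in the stadium}

The eigenfunctions of an ergodic billiard equidistribute at high energy, apart from a subsequence of density zero \cite{gl,zz}. Much less is known about the size of the exceptional subsequence. The standard test case is the Bunimovich stadium \cite{bu}, the set $S_t$ of points at distance less than $1$ from the segment $[0,2t]\times\{0\}$, with Dirichlet boundary conditions. Here the expected exceptions are the \emph{bouncing ball modes} \cite{oh}, which resemble eigenfunctions of the central rectangle. Put
\[
\sigma_n=n\pi/2,\qquad \phi_n(y)=\sin(\sigma_n(1-y)),\qquad u_n(x)=\int u(x,y)\phi_n(y)\,dy .
\]
The normalized eigenfunctions of the rectangle, which we extend by zero, and their eigenvalues are
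\[
\psi_{m,n}=t^{-1/2}\sin(m\pi x/2t)\,\phi_n(y),\qquad \beta^0_{m,n}(t)=\sigma_n^2+(m\pi/2t)^2 .
\]

In this paper we study how many of the labels $(m,n)$ correspond to eigenfunctions of the stadium. Tanner \cite{ta} and B\"acker, Schubert and Stifter \cite{bss} predicted that the number below energy $E$ grows like $E^{3/4}$. This is the number of labels with $m\lesssim n^{1/2}$, the range where the longitudinal energy is less than the gap between transverse levels. L\"ock, B\"acker and Ketzmerick \cite{lbk} compared decay rates with the mean level spacing. They arrived at the exponent $5/8$ for the cosine billiard, but reaffirmed $3/4$ for the stadium.

The predictions of \cite{ta,bss} come from quantization rules, which correct $\beta^0_{m,n}$ to account for the caps. We treat a whole class of rules at once. Fix a compact interval $T=[t_1,t_2]\subset(0,\infty)$ and $L\ge2$. A \emph{quantization rule} is a family of functions $\beta_{m,n}\colon T\to\mathbb R$, $m\le n^{1/2}$, such that
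\begin{equation}\label{e:rule}
|\beta_{m,n}-\beta^0_{m,n}|\le Lm^2n^{-1/2},\qquad \operatorname{Lip}(\beta_{m,n}-\beta^0_{m,n})\le Ln^{1/2}.
\end{equation}
For example, we may take $\beta^0_{m,n}$ itself. We may also lengthen the rectangle by a constant times $n^{-1/2}$, which is the leading effect of the adiabatic approximation.

We say that $(m,n)$ is \emph{realized} at $t$ if $S_t$ has a normalized eigenfunction $u$, with eigenvalue $\lambda$, such that
\begin{equation}\label{e:real}
|\lambda-\beta_{m,n}(t)|\le L,\qquad \|u_n\|^2_{L^2(0,2t)}\ge1/L .
\end{equation}
By Weyl's law, the first condition allows an error of a fixed number of mean level spacings. The set of such $t$ is closed.

\begin{thm}\label{t:count}
There is $c_0\in(0,1)$, depending only on $T$, with the following property. Given $L$ and a quantization rule, let $N(E,t)$ be the number of labels realized at $t$ with $\sigma_n^2\le E$ and $m\le c_0n^{1/2}$. Then there is $C$ such that for large $E$
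\[
C^{-1}E^{5/8}\le\int_TN(E,t)\,dt\le CE^{5/8},
\]
and for almost every $t\in T$ we have $N(E,t)=E^{5/8+o(1)}$ as $E\to\infty$.
\end{thm}

The number of labels being tested is comparable to $E^{3/4}$, so the $3/4$ law fails for every such rule. We will deduce Theorem \ref{t:count} from Theorem \ref{t:label} below, which treats one label at a time and allows more general rules in the upper bound. The lower bound also has a form in which no rule appears.

\begin{cor}\label{c:var}
For almost every $t>0$ and every $\delta>0$, $S_t$ has an orthonormal sequence of eigenfunctions whose distance to the set of all $\psi_{m,n}$ tends to $0$, and at least $E^{5/8-\delta}$ of which have eigenvalue at most $E$, for $E$ large.

Moreover, let $a\ge0$ be continuous, supported in a cap, and with mean $\bar a>0$ over $S_t$. Let $(\varphi_i)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_i$, each even or odd about $x=t$. Then for $E$ large
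\begin{equation}\label{e:var}
\frac1{\#\{i:\lambda_i\le E\}}\sum_{\lambda_i\le E}\Big|\int a|\varphi_i|^2-\bar a\Big|^2\ge E^{-3/8-\delta}.
\end{equation}
\end{cor}

The semiclassical formula of \cite{eck} for the left side of \eqref{e:var} gives $E^{-1/2}$, up to a logarithm when classical correlations decay like the reciprocal of time. Thus it fails for the stadium, as was anticipated heuristically in \cite{bss2}.

Let us state the limits of these results. They concern almost every $t$, and labels with $m>c_0n^{1/2}$ are not treated. The upper bound uses the energy condition in \eqref{e:real}. If modes are counted by overlap alone, as in the numerics of \cite{lbk}, then we prove only the lower bound.

The first rigorous result on exceptional eigenfunctions of the stadium is due to Hassell \cite{ha}. He showed, by averaging in $t$, that for almost every $t$ some quantum limit gives positive mass to the bouncing ball orbits. Li and Liu \cite{ll} deduced non-equidistribution in physical space. The existence of bouncing ball modes in ergodic billiards is the subject of recent work of Li and Zworski \cite{lz}, and we claim no priority for existence as such. Restrictions on how sharply eigenfunctions can concentrate are proved in \cite{bz,bhw}. To our knowledge, the exponent $5/8$ has not previously been established from either side. The decay rate $m^2n^{-1/2}$ which underlies it is known heuristically in other geometries \cite{we,bs,lbk}.

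\subsection{Threshold estimates on the half stadium}

The analytic input concerns the waveguide
\[
\Omega=W\cup\big([0,\infty)\times(-1,1)\big),\qquad W=\{x<0,\ x^2+y^2<1\},
\]
near the threshold $\sigma_n^2$. With $c_*>0$ a small constant, we call $z=k^2+i\eta$ \emph{admissible} if
\[
\sigma_n^2\le k^2\le\sigma_n^2+n,\qquad |\eta|\le c_*n^{1/2}.
\]
Put $\xi_j=(z-\sigma_j^2)^{1/2}$ for $j\le n$ and $\kappa_j=(\sigma_j^2-z)^{1/2}$ for $j>n$, using the principal branch. Then $k$ is comparable to $n$, and
\begin{equation}\label{e:gaps}
|\xi_j|^2\ge n(n-j)\quad(j\le n),\qquad \re\kappa_j^2\ge3n\quad(j>n).
\end{equation}
Let $\mathcal V_z$ be the space of $u\in H^2_{\rm loc}(\overline\Omega)$ such that $(\Delta+z)u=0$, $u|_{\partial\Omega}=0$, and $u_j(x)=u_j(0)e^{-\kappa_jx}$ for $j>n$ and $x\ge0$. For such $u$ put
\[
e_j=|u_j'(0)|^2+|\xi_j|^2|u_j(0)|^2\quad(j\le n),\qquad
\|u\|_*^2=\|u\|^2_{L^2(W)}+\sum_{j>n}\|u_j\|^2_{L^2(0,\infty)} .
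\]

\begin{thm}\label{t:cap}
There are $c_*,C>0$ such that for $n$ large, $z$ admissible, and $u\in\mathcal V_z$,
\begin{equation}\label{e:upper}
n\|u\|_*^2+n^{1/2}|u_n(0)|^2\le C\sum_{j\le n}\frac{e_j}{n^{1/2}+|\xi_j|}.
\end{equation}
If in addition $|z-\sigma_n^2|\le c_*n$, then
\begin{equation}\label{e:leak}
e_n\le Cn^{1/2}\sum_{j<n}\frac{e_j}{|\xi_j|}.
\end{equation}
\end{thm}

For real $z$, these estimates imply that a slow wave in the $n$th channel loses a fraction comparable to $\xi_nn^{-1/2}$ of its flux on reflection from the cap.

The idea behind \eqref{e:upper} is that of Christiansen and Datchev \cite{cd}. Near a threshold, a high energy problem on a cigar-shaped end becomes a low energy problem for a repulsive potential with a large coupling constant. They control that problem uniformly in the coupling, using a multiplier $w(x)\partial_x$ and a Poincar\'e inequality. Here the potential is roughly $\sigma_n^2x^2$, but variables do not separate and the channels interact at leading order. Applied directly, the multiplier gives a bound in terms of $\sum e_j$, which is too weak. We apply it instead to averages of $u$ along a flow tangent to the boundary, one for each dyadic length scale. Rellich identities in the caps were used earlier in \cite{bhw}.

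We prove Theorem \ref{t:cap} in \S\ref{s:cap}.

\subsection{Notation}

Constants $C$ and $c$ are positive, may change between occurrences, and may depend on $T$. Dependence on $L$ is shown by a subscript. We write $A\asymp B$ for $cB\le A\le CB$, and $\eta_\pm=\max(\pm\eta,0)$. The semicircle in $\partial W$ is $\gamma$. The norm and inner product of $L^2(\{0\}\times(-1,1))$ are $\|\cdot\|_0$ and $\langle\cdot,\cdot\rangle_0$.

We use two standard facts about convex domains \cite[Chapter 3]{gr}. Weak solutions of the Dirichlet problem with $L^2$ data are locally $H^2$ up to the boundary, and
\begin{equation}\label{e:h2}
\|\nabla^2h\|_{L^2(W)}\le\|\Delta h\|_{L^2(W)},\qquad h\in H^2(W)\cap H^1_0(W).
\end{equation}

\section{Estimates on the half stadium}\label{s:cap}

In this section we prove Theorem \ref{t:cap}. Let $\ell_0=Rk^{-1/2}$, with $R\ge2$ to be chosen. For $\ell\in[\ell_0,1]$ put
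\[
w=e^{x/\ell},\qquad d=\min(|x|,\ell),\qquad \|h\|_w^2=\int_Ww|h|^2 .
\]

\subsection{A multiplier estimate}

\begin{lem}\label{l:mult}
If $R$ is large and $c_*$ is small, then the following holds. Let $v\in H^2(W)$ vanish on $\gamma$ and satisfy $v_j'(0)=-\kappa_jv_j(0)$ for $j>n$. Put
\[
f=(\Delta+z)v,\qquad D=\sum_{j\le n}\big(|v_j'(0)|^2+|\xi_j|^2|v_j(0)|^2\big).
\]
Then
\begin{equation}\label{e:mult}
\|v_x\|_w^2+k^2\|dv\|_w^2+k\|v\|_w^2+k\ell\|v\|_0^2\le C\big(\ell D+\ell^2\|f\|_w^2\big).
\end{equation}
\end{lem}

\begin{proof}
Let $g=(\Delta+k^2)v=f-i\eta v$. Multiplying by $2w\bar v_x+w'\bar v$ and integrating by parts gives
\begin{multline*}
\int_\gamma w|x||\partial_\nu v|^2+\frac2\ell\|v_x\|_w^2+\frac1{2\ell^2}\|v\|_0^2\\
=M+\frac1\ell\re\langle v_x,v\rangle_0+\frac1{2\ell^3}\|v\|_w^2-\re\int_Wwg\,(2\bar v_x+\ell^{-1}\bar v),
\end{multline*}
where $M=\sum_j\big(|v_j'(0)|^2+(k^2-\sigma_j^2)|v_j(0)|^2\big)$. For $j>n$, the summand in $M$ is $2(\im\kappa_j)^2|v_j(0)|^2\le c_*^2|v_j(0)|^2$, and $\re v_j'(0)\overline{v_j(0)}\le0$. Hence
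\begin{equation}\label{e:bdry}
M\le D+c_*^2\|v\|_0^2,\qquad\re\langle v_x,v\rangle_0\le D^{1/2}\|v\|_0 .
\end{equation}
With $\mathcal R=\ell D+\ell^2\|g\|_w^2+\ell^{-2}\|v\|_w^2$, we obtain
\begin{equation}\label{e:first}
\ell\int_\gamma w|x||\partial_\nu v|^2+\|v_x\|_w^2+\ell^{-1}\|v\|_0^2\le C\mathcal R.
\end{equation}

Next let $\varrho=d^2w$, so that $\varrho(0)=0$, $\varrho\le\ell|x|w$, and $|\varrho'|\le3dw$. Multiplying $g$ by $\varrho(2y\bar v_y+\bar v)$ and by $\varrho\bar v$ gives
\begin{align*}
2\|dv_y\|_w^2&=\int_\gamma\varrho y^2|\partial_\nu v|^2-\re\int_W(\varrho'v_x+\varrho g)(2y\bar v_y+\bar v),\\
k^2\|dv\|_w^2&=\|d\nabla v\|_w^2+\re\int_W(\varrho'v_x+\varrho g)\bar v .
\end{align*}
The Poincar\'e inequality in $y$ gives $\|dv\|_w\le\|dv_y\|_w$. So \eqref{e:first} and the first identity give $\|dv_y\|_w^2\le C\mathcal R$, and then the second gives $k^2\|dv\|_w^2\le C\mathcal R$.

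Where $|x|\ge k^{-1/2}$ we have $k\le k^2d^2$. On $[-2k^{-1/2},0]$ we have $w\asymp1$, and we use the Poincar\'e inequality in $x$, extending $v$ by zero across $\gamma$. Together these give
\[
k\|v\|_w^2\le C(\|v_x\|_w^2+k^2\|dv\|_w^2)\le C\mathcal R\le C(\ell D+\ell^2\|f\|_w^2)+C(c_*^2+R^{-2})k\|v\|_w^2 .
\]
The constants so far are independent of $R$ and $c_*$, so we can fix these to absorb the last term. Then $\mathcal R\le C(\ell D+\ell^2\|f\|_w^2)$, which bounds the first three terms of \eqref{e:mult}. For the fourth, use \eqref{e:first} with $\ell_0$ in place of $\ell$, together with $\ell_0e^{x/\ell_0}\le\ell e^{x/\ell}$.
\end{proof}

\subsection{Averaging along a flow}

Parametrize $\Omega$ by $(s,\upsilon)\in\mathbb R\times(-1,1)$, with $(x,y)=(\tanh s,\upsilon\sech s)$ for $s\le0$ and $(x,y)=(s,\upsilon)$ for $s\ge0$. Let $Z=\partial_s$. Then $Z=\partial_x$ for $x\ge0$, while in $W$
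\begin{equation}\label{e:comm}
Z=\partial_x-x\mathcal E,\qquad[\Delta,Z]=-2x\Delta-2\partial_x\mathcal E,\qquad\text{where }\mathcal E=x\partial_x+y\partial_y .
\end{equation}
The time $r$ flow of $Z$ is $C^{1,1}$ and preserves $\partial\Omega$. Its derivatives of order at most two, and those of its inverse, are $O(e^{C|r|})$.

Let $u\in\mathcal V_z$, let $A\ge2$ be a constant to be chosen, and put
\[
K=Ak\ell,\qquad v(s,\upsilon)=K\int_0^\infty e^{-Kr}u(s+r,\upsilon)\,dr,\qquad\text{so that }(K-Z)v=Ku .
\]
The integral converges because $|\im\xi_j|\le n^{1/4}$. Both $v$ and $Zv=K(v-u)$ lie in $H^2_{\rm loc}(\overline\Omega)$ and vanish on $\partial\Omega$. In the interior they are $C^1$, and smooth up to $x=0$ from each side.

For $x\ge0$ we have $(\Delta+z)v=0$, and
\[
v_j=\frac{K(Ku_j+u_j')}{K^2+\xi_j^2}\quad(j\le n),\qquad v_j=\frac{Ku_j}{K+\kappa_j}\quad(j>n).
\]
Thus Lemma \ref{l:mult} applies to $v$, with
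\begin{equation}\label{e:D}
D\le C\sum_{j\le n}\frac{K^2e_j}{K^2+|\xi_j|^2}.
\end{equation}
It remains to estimate $f=(\Delta+z)v$.

\begin{lem}\label{l:f}
Put $B^2=\ell D+\ell^2\|f\|_w^2+k^2\|xu\|_w^2$. For $k\ge A$ we have, with $C$ independent of $A$,
\[
\|Zv\|_w^2+k^{-2}\sum_{j>n}|\kappa_j|^3|v_j(0)|^2\le CB^2,\qquad\ell^2\|f\|_w^2\le CA^{-1}B^2 .
\]
\end{lem}

\begin{proof}
We use two general inequalities. The measure $w\,dx\,dy=w\sech^3\!s\,ds\,d\upsilon$ has a density which increases with $s$ in $W$. Integrating by parts along flow lines therefore gives
\begin{equation}\label{e:transport}
K^2\|h\|_w^2\le\|(K-Z)h\|_w^2+K\|h\|_0^2
\end{equation}
for $h$ smooth in $W$ up to the open diameter. Also, if $h\in H^2(W)$ vanishes on $\gamma$, then pairing $(\Delta+z)h$ with $wh$ and using $\ell^{-1}\le k$ gives
\begin{equation}\label{e:energy}
\tfrac12\|\nabla h\|_w^2\le\tfrac32k^2\|h\|_w^2+\|h\|_w\|(\Delta+z)h\|_w+\re\langle h_x,h\rangle_0 .
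\end{equation}

By Lemma \ref{l:mult}, the left side of \eqref{e:mult} is at most $CB^2$. We have $(K-Z)(xv)=Kxu-(1-x^2)v$ and $k/K\le\ell^{-1}\le k^{1/2}$, so \eqref{e:transport} gives $k\|xv\|_w\le CB$. Now apply \eqref{e:energy} to $v$, using \eqref{e:bdry}, and to $xv$, using $(\Delta+z)(xv)=xf+2v_x$. We get
\[
\|\nabla v\|_w\le Ck^{1/2}B,\qquad\|x\nabla v\|_w\le CB,\qquad\|Zv\|_w\le CB .
\]
We have $\|x\Delta v\|_w\le CkB$. In any second derivative of $xw^{1/2}v$, the terms where a derivative falls on $xw^{1/2}$ have $L^2$ norm at most $C\ell^{-1}\|\nabla v\|_w+C\ell^{-2}\|v\|_w\le CkB$. So \eqref{e:h2} gives $\|x\nabla^2v\|_w\le CkB$.

Next take $h=Zv$ in \eqref{e:energy}. Here $(\Delta+z)h=Kf$, and $K\|f\|_w\le AkB\le k^2B$. Computing the boundary term from the side $x>0$ gives
\[
\re\langle h_x,h\rangle_0=\re\sum_jv_j''(0)\overline{v_j'(0)}\le CkD-\tfrac12\sum_{j>n}|\kappa_j|^3|v_j(0)|^2 .
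\]
Consequently
\[
\|\nabla Zv\|_w^2+\sum_{j>n}|\kappa_j|^3|v_j(0)|^2\le Ck^2B^2,
\]
which completes the proof of the first estimate.

Applying $\Delta+z$ to $(K-Z)v=Ku$ gives $(K-Z)f=[\Delta,Z]v$ in $W$. By \eqref{e:comm} and $v_x=Zv+x\mathcal Ev$,
\[
\|[\Delta,Z]v\|_w\le C\big(\|\nabla Zv\|_w+\|\nabla v\|_w+\|x\nabla^2v\|_w\big)\le CkB .
\]
Continuity of $\partial_xZv$ across $x=0$ gives $v_{xx}(0-,y)=v_{xx}(0+,y)+yv_y(0,y)$. Hence $f(0-,y)=yv_y(0,y)$, and
\[
\|f\|_0^2\le\sum_j\sigma_j^2|v_j(0)|^2\le2k^2\|v\|_0^2+k^{-1}\sum_{j>n}|\kappa_j|^3|v_j(0)|^2\le Ck\ell^{-1}B^2 .
\]
Now \eqref{e:transport} gives $K^2\|f\|_w^2\le CAk^2B^2$, which is the second estimate.
\end{proof}

\begin{proof}[Proof of \eqref{e:upper}]
For $A$ large, Lemma \ref{l:f} gives $B^2\le2\ell D+2k^2\|xu\|_w^2$. Put $d_*=\max(d,k^{-1/2})\le\ell$. Since $u=v-Zv/K$, the two lemmas give
\[
k^2\|d_*u\|_w^2+k\ell\|v\|_0^2\le C\ell D+CA^{-1}k^2\|xu\|_w^2 .
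\]
Divide by $k^2\ell^2$ and sum over $\ell=2^i\ell_0\le1$, $i\ge0$, remembering that $v$ and $D$ depend on $\ell$. For $x\in[-1,0]$ we have
\[
\sum_\ell\ell^{-2}d_*^2e^{x/\ell}\ge c,\qquad\sum_\ell\ell^{-2}x^2e^{x/\ell}\le C .
\]
So we may fix $A$ large enough to absorb the last term. Let $\Phi$ be the sum on the right of \eqref{e:upper}. Using \eqref{e:D} and $\sum_\ell K/(K^2+|\xi_j|^2)\le C/(k^{1/2}+|\xi_j|)$, we obtain
\begin{equation}\label{e:summed}
\|u\|_{L^2(W)}^2+\sum_\ell\frac{\|v\|_0^2}{k\ell}\le C\sum_\ell\frac D{k^2\ell}\le\frac{C\Phi}k .
\end{equation}
The terms with $\ell=\ell_0$, together with $u_n=v_n-v_n'/K$, give $k^{1/2}|u_n(0)|^2\le C\Phi$.

It remains to bound $\sum_{j>n}|u_j(0)|^2/|\kappa_j|$ by $C\Phi/k$. If $|\kappa_j|\le k$, choose $\ell$ with $|\kappa_j|\le2k\ell\le C|\kappa_j|$. Then $|u_j(0)|\le2|v_j(0)|$, and \eqref{e:summed} controls these terms. If $|\kappa_j|>k$, take the largest $\ell$, so that $|u_j(0)|\le2|\kappa_j||v_j(0)|/k$. By Lemma \ref{l:f}, these terms sum to at most $Ck^{-2}B^2\le C\Phi/k$.
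\end{proof}

\subsection{The paraxial limit}

We prove \eqref{e:leak} by compactness. A failure would produce a solution of a periodically kicked Schr\"odinger equation which does not radiate. We exclude such a solution using the fact that the cap is circular.

\begin{proof}[Proof of \eqref{e:leak}]
Suppose that \eqref{e:leak} fails for every choice of constants. Then there is a sequence with $n\to\infty$ and $z$ admissible along which
\[
(z-\sigma_n^2)/n\to0,\qquad e_n=\sigma_n,\qquad\sum_{j<n}e_j/|\xi_j|=o(n^{1/2}).
\]
We may assume that $u$ has the same parity in $y$ as $\phi_n$, so that only the channels $j=n+2l$ occur. Extend $u$ by zero to $\mathbb R\times(-1,1)$, and put $\sigma=\sigma_n$, $X=\sigma^{1/2}x$, and $s=1-y$.

\emph{Step 1: the limit.} By \eqref{e:upper}, $\sigma^{1/2}\|u\|_*^2$ and $u_n(0)$ are bounded. Hence $|\partial_Xu_n(0)|\to1$. On bounded intervals of $X>0$ we have $\sum_{j<n}|u_j|^2\le C\sum_{j<n}e_j/|\xi_j|^2\to0$. Passing to a subsequence and adjusting phases, we may assume that each $u_{n+2l}$ converges weakly in $L^2_{\rm loc}(dX)$ to a function $V_l$. The function $V(X,s)=\sum_lV_l(X)e^{i\pi ls}$ has period $2$ in $s$, and
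\begin{equation}\label{e:series}
V(X,s)=X-\alpha+\sum_{l>0}c_le^{-\sqrt{2\pi l}X}e^{i\pi ls}\quad(X>0),\qquad V-\Psi\in L^2(\mathbb R\times(0,2)).
\end{equation}
Here $\alpha\in\mathbb C$, $|c_l|^2\le Cl^{1/2}$, and $\Psi=(X-\alpha)1_{X>0}$.

By parity, $\int_0^2u\cos(\sigma_js)\,ds=0$ for $j=n+2l$. Comparing Fourier coefficients therefore shows that
\begin{equation}\label{e:weak}
ue^{\mp i\sigma s}\rightharpoonup\pm V(X,\pm s)/2i\qquad\text{on }0<s<2 .
\end{equation}

\emph{Step 2: the limiting equation.} The upper boundary of $\Omega$ is $s=h(x)$, where $\sigma h\to q(X)/2$ and $q(X)=X^21_{X<0}$. Let $\chi$ be compactly supported in $\mathbb R\times(-3/2,3/2)$, of class $C^1$, and smooth up to $X=0$ from each side. The function
\[
\Lambda=\chi(X,s-h)e^{-i\sigma(s-h)}-\chi(X,h-s)e^{i\sigma(s-h)}
\]
is in $H^2$ and vanishes on $\partial\Omega$, so $\int_\Omega u(\Delta+z)\Lambda=0$. Put $\zeta=e^{\pm iq/2}\chi$ for $\pm s>0$. Then, uniformly,
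\[
\sigma^{-1}(\Delta+z)\Lambda=\sum_\pm\pm e^{\mp i\sigma s}(\zeta_{XX}-2i\zeta_s)(X,\pm s)+o(1).
\]
By \eqref{e:weak} we get $\iint_{s\ne0}V(\zeta_{XX}-2i\zeta_s)=0$.

Taking $\zeta$ supported in $s\neq0$ shows that $2iV_s+V_{XX}=0$ for $0<s<2$. Since $e^{is\partial_X^2/2}\Psi-\Psi$ is continuous in $s$ with values in $L^2$, so is $V-\Psi$ on $[0,2]$. Let $V^+$ and $V^-$ be the traces of $V$ at $s=0+$ and $s=2-$. Taking general $\zeta$ now gives
\begin{equation}\label{e:kick}
V^+=e^{-iq}V^- .
\end{equation}
By \eqref{e:series}, for $X>0$ both traces equal a function $F$. This function is holomorphic for $\re X>0$, obeys $|F|\le C|X|$ for $\re X\ge1$, and is not identically zero.

\emph{Step 3: the trace on the axis is analytic.} Let $\mathcal U=e^{i\partial_X^2/2}$, which has kernel $(2\pi i)^{-1/2}e^{i(Y-X)^2/2}$. Let $\varphi=V(\cdot,1)=\mathcal UV^+$, so that $V^-=\mathcal U\varphi$. Expanding the square in the kernel and using Fourier inversion gives
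\[
(\mathcal Ue^{-iX^2}\mathcal U\varphi)(Y)=-ie^{iY^2}\varphi(-Y)
\]
on tempered distributions. Write \eqref{e:kick} as $V^+=e^{-iX^2}V^-+(1-e^{-iX^2})F1_{X>0}$ and apply $\mathcal U$. This gives $\varphi(Y)+ie^{iY^2}\varphi(-Y)=G(Y)$, where
\[
G(Y)=(2\pi i)^{-1/2}e^{iY^2/2}\int_0^\infty e^{-iYX}\big(e^{iX^2/2}-e^{-iX^2/2}\big)F(X)\,dX .
\]
The integral is understood with a factor $e^{-\epsilon X}$, $\epsilon\downarrow0$. Eliminating $\varphi(-Y)$, we have
\begin{equation}\label{e:solve}
(1+e^{2iY^2})\varphi(Y)=G(Y)-ie^{iY^2}G(-Y).
\end{equation}

We claim that $G$ is entire, and that on $\Sigma=\{|\im Y|\le|\re Y|/2\}$ it obeys
\begin{equation}\label{e:G}
|G(Y)|\le Ce^{C|Y|}\big(1+|e^{iY^2}|\big).
\end{equation}
The integral over $[0,1]$ is entire of exponential type. Put $I_\pm(Y)=\int_1^\infty e^{-iYX\pm iX^2/2}F\,dX$. Rotating the contour to $1+e^{\pm i\pi/4}\mathbb R_+$ shows that $I_\pm$ is entire. For $Y\in\Sigma$ with $\re Y\le0$, this contour also gives $|I_+|\le Ce^{|Y|}$.

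For $Y\in\Sigma$ with $\re Y>0$, use instead the segment $X=1+rY$, $0\le r\le1$, followed by the ray $1+Y+e^{i\pi/4}\mathbb R_+$. On the segment the exponent is $i(r^2/2-r)Y^2+O(1+|Y|)$. On the ray it is $i(X-Y)^2/2-iY^2/2$. Thus $|I_+|\le Ce^{C|Y|}(1+|e^{-iY^2/2}|)$ on $\Sigma$. By conjugation, $|I_-|\le Ce^{C|Y|}(1+|e^{iY^2/2}|)$ there, and \eqref{e:G} follows.

The zeros of $1+e^{2iY^2}$ are simple and lie on the two axes. Since $\varphi\in L^2_{\rm loc}(\mathbb R)$, the right side of \eqref{e:solve} vanishes at the real ones. Hence $\varphi$ extends holomorphically to a neighborhood of $\Sigma$. Where $Y^2$ has distance at least $1/2$ from $\pi/2+\pi\mathbb Z$, we have $|1+e^{2iY^2}|\ge c(1+|e^{iY^2}|)^2$. By \eqref{e:G} and the maximum principle, $|\varphi|\le Ce^{C|Y|}$ on all of $\Sigma$.

\emph{Step 4: contradiction.} We have $V^\mp(X)=(\pm2\pi i)^{-1/2}\int e^{\pm i(X-Y)^2/2}\varphi(Y)\,dY$. Insert $e^{-\epsilon Y^2}$, rotate the contour to $e^{\pm i\pi/8}\mathbb R\subset\Sigma$, and let $\epsilon\downarrow0$. This shows that $V^+$ and $V^-$ are entire. They agree for $X>0$, and hence everywhere. Then \eqref{e:kick} forces them to vanish for $X<0$, so $F\equiv0$, a contradiction.
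\end{proof}

\section{Estimates for a single label}

Our main estimate locates the transition at $m\sim n^{1/4}$.

\begin{thm}\label{t:label}
There are $c_0,C>0$, depending only on $T$, such that the following hold.
\begin{enumerate}
\item Let $m,n\ge1$ and $\epsilon\in(0,1)$. For $t\in T$ outside a set of measure at most $C\epsilon^{-1}mn^{-1/4}$, $S_t$ has a normalized eigenfunction $u$, with eigenvalue $\lambda$, such that
\[
\|u-\psi_{m,n}\|_{L^2(S_t)}\le\epsilon,\qquad|\lambda-\beta^0_{m,n}(t)|\le\epsilon mn^{-1/4}.
\]
It has the same parity about $x=t$ as $\psi_{m,n}$, and $\lambda$ is simple in that parity class.
\item Let $m\le c_0n^{1/2}$, and suppose that $|\beta_{m,n}-\beta^0_{m,n}|\le Lm$ and $\operatorname{Lip}(\beta_{m,n}-\beta^0_{m,n})\le Ln^{1/2}$. Then the set of $t\in T$ at which $(m,n)$ is realized has measure at most $C_Ln^{1/2}m^{-2}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{t:count} and Corollary \ref{c:var}]
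By part (2),
\[
\int_TN(E,t)\,dt\le C_L\sum_{\sigma_n^2\le E}\ \sum_{m\ge1}\min(1,n^{1/2}m^{-2})\le C_LE^{5/8}.
\]
Markov's inequality and the Borel--Cantelli lemma, along dyadic $E$, give $N(E,t)\le E^{5/8+o(1)}$ for almost every $t$.

If $\epsilon\le1/4$ and $m\le n^{1/4}/2$, then by \eqref{e:rule} the eigenfunction of part (1) satisfies \eqref{e:real}. Taking $\epsilon=1/4$ and summing over $m\le cn^{1/4}$ gives the lower bound for $\int_TN\,dt$.

Now fix $\delta\in(0,1/4)$. Consider the labels with $2^i\le n<2^{i+1}$ and $m\le2^{i(1/4-\delta)}$, and take $\epsilon=2^{-i\delta/2}$. The set of $t$ which are exceptional for more than half of these labels has measure at most $C2^{-i\delta/2}$, which is summable in $i$. So for almost every $t$ and all large $E$, we obtain at least $cE^{5/8-\delta/2}$ labels with eigenfunctions below $E$. This finishes the proof of Theorem \ref{t:count}.

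Since the $\psi_{m,n}$ are orthonormal, distinct labels give eigenfunctions which are not proportional. By simplicity they are orthogonal, and up to phases they belong to every basis $(\varphi_i)$ as in Corollary \ref{c:var}. Along them $\int a|\varphi_i|^2\to0$, so Weyl's law gives \eqref{e:var}.
\end{proof}

\section{Proof of Theorem \ref{t:label}}

\subsection{Outline of proof}

We describe eigenfunctions by the scattering matrix of the cap, as in \cite{ds}. Following Hassell \cite{ha}, we then average in $t$. The channels $j<n$ oscillate rapidly in $t$, so averaging over a short interval has the effect of absorbing them. This is an instance of spectral averaging, as in \cite{sw}. It turns \eqref{e:upper} into a proof of part (1), and \eqref{e:leak} into a proof of part (2).

Put
\[
\tau=n^{-1/2},\qquad\theta=mn^{-1/2},\qquad\Gamma=m^2n^{-1/2}.
\]
We may assume that $n$ is large. We cover $T$ by at most $C/\tau$ intervals $J\subset T$ of length $\tau$, and work on one of them, with midpoint $t_0$.

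\subsection{Model operators and the scattering matrix}\label{s:model}

Let $P_t$ be $-\Delta$ on $S_t\cap\{x<t\}$, with the Dirichlet condition on $\partial S_t$. At $x=t$ we impose the Neumann condition if $\varsigma=1$ and the Dirichlet condition if $\varsigma=-1$. These are the two parity classes of the stadium.

The model operator $\widetilde P_t$ is obtained by making the channels $j>n$ infinitely long. It acts on
\[
L^2(W)\oplus\bigoplus_{j\le n}L^2(0,t)\oplus\bigoplus_{j>n}L^2(0,\infty),
\]
with quadratic form $\|\nabla u\|_{L^2(W)}^2+\sum_j\int(|u_j'|^2+\sigma_j^2|u_j|^2)$. Functions in the form domain vanish on $\gamma$ and match at $x=0$. If $\varsigma=-1$, they also satisfy $u_j(t)=0$ for $j\le n$. The spectrum of $\widetilde P_t$ below $\sigma_{n+1}^2$ is discrete.

Fix $\chi\in C^\infty(\mathbb R)$ with $\chi=0$ for $x\le t_1/4$ and $\chi=1$ for $x\ge t_1/2$. Let $\varphi$ be a normalized eigenfunction of either operator, with eigenvalue $\lambda\le\sigma_n^2+n$. Define $\varphi^\flat$ by multiplying $\varphi_j$ by $1-\chi$ for each $j>n$. These $\varphi_j$ are multiples of $e^{-\kappa_jx}$ or of $e^{-\kappa_jx}+\varsigma e^{-\kappa_j(2t-x)}$. So $\varphi^\flat$ is in the domain of both operators, and by \eqref{e:gaps}
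\begin{equation}\label{e:flat}
\|\varphi-\varphi^\flat\|+\|(P_t-\lambda)\varphi^\flat\|+\|(\widetilde P_t-\lambda)\varphi^\flat\|\le Ce^{-c\sqrt n}.
\end{equation}

For $u\in\mathcal V_z$, with $\xi_n\ne0$, write
\[
u_j=\xi_j^{-1/2}(a_je^{-i\xi_jx}+b_je^{i\xi_jx}),\qquad\text{so that }e_j=2|\xi_j|(|a_j|^2+|b_j|^2),\qquad j\le n .
\]
Let $a,b\in\mathbb C^n$ be the vectors of amplitudes, and let $a_<,b_<$ be their first $n-1$ components. The boundary condition at $x=t$ in the $j$th channel is
\begin{equation}\label{e:end}
a_j=\varsigma e^{2it\xi_j}b_j .
\end{equation}

Green's identity gives $\sum_{j\le n}\im u_j'(0)\overline{u_j(0)}=-\eta\|u\|_*^2$. The $j$th term on the left is
\[
|b_j|^2-|a_j|^2+O\big(|\eta||\xi_j|^{-2}\big)(|a_j|^2+|b_j|^2).
\]
Thus $|a|=|b|$ when $\eta=0$. In general, \eqref{e:upper} gives
\begin{equation}\label{e:flux}
|b|^2-|a|^2\le\sum_{j\le n}\epsilon_j(|a_j|^2+|b_j|^2),\qquad\epsilon_j=C\Big(\frac{\eta_-}n+\frac{|\eta|}{|\xi_j|^2}\Big).
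\end{equation}
Below we always have $\epsilon_j\le1/2$. Then $a=0$ implies $b=0$, and hence $u=0$ by \eqref{e:upper}.

Prescribing $a$ is a boundary value problem on $W$. Its conditions at $x=0$ are $u_j'-i\xi_ju_j=-2i\xi_j^{1/2}a_j$ for $j\le n$, and $u_j'+\kappa_ju_j=0$ for $j>n$. Its sesquilinear form is a compact perturbation of a coercive one. By the Fredholm alternative, each $a$ determines a unique $u\in\mathcal V_z$. The resulting matrix $\mathcal S(z)\colon a\mapsto b$ is holomorphic in $z$, and unitary for real $z$.

\subsection{Analysis when $m\lesssim n^{1/4}$}

Here we prove part (1), with $\varsigma=(-1)^{m+1}$. It is enough to do so with $C\epsilon$ in place of $\epsilon$ in the bound on $u-\psi_{m,n}$. We may assume $\epsilon\le c$ and $\Gamma^{1/2}\le c\epsilon$, with $c$ small. Put
\[
p=\epsilon\Gamma^{1/2},\qquad E_0=\beta^0_{m,n}(t_0),\qquad I=[E_0-4p,E_0+4p].
\]
Then $\Gamma\le cp$ and $p\le c\epsilon^2$. For $t\in J$ we have $|\beta^0_{m,n}(t)-E_0|\le C\Gamma\le p/4$. All $z\in I$ are admissible and have $\xi_n\asymp m$. Let $\psi$ be the restriction of $\sqrt2\psi_{m,n}$ to $x<t$.

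\begin{lem}\label{l:wegner}
For $t\in J$ outside a set of measure at most $Cp\tau/\epsilon^2$, the operator $\widetilde P_t$ has at most one eigenvalue in $I$, counted with multiplicity. Its normalized eigenfunction is within $C\epsilon$ of the line $\mathbb C\psi$.
\end{lem}

\begin{proof}
Rescale the channels $j\le n$ to unit length. Then the form and the inner product depend analytically on $t$, on a fixed domain. By \cite[Chapter VII]{ka}, the eigenvalues near $I$ form analytic branches $\lambda_\alpha(t)$, with analytic orthonormal eigenfunctions $u^\alpha(t)$. We regard these as elements of $\mathcal V_{\lambda_\alpha(t)}$ satisfying \eqref{e:end} for all $j\le n$.

Differentiating the weak eigenvalue equation shows that, whenever $\lambda_\alpha(t)=\lambda_{\alpha'}(t)$,
\begin{equation}\label{e:had}
-\lambda_\alpha'(t)\delta_{\alpha\alpha'}=\frac1t\sum_{j\le n}\int_0^t\big(\partial_xu_j^\alpha\,\overline{\partial_xu_j^{\alpha'}}+\xi_j^2u_j^\alpha\overline{u_j^{\alpha'}}\big)\,dx=4\sum_{j\le n}\xi_jb_j^\alpha\overline{b_j^{\alpha'}} .
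\end{equation}
In particular $\lambda'_\alpha<0$.

Fix $E\in I$. To each pair $(\alpha,t)$ with $t\in J$ and $\lambda_\alpha(t)=E$, associate the function
\[
h(\omega)=\big(b_j1_{[0,\xi_j]}(\omega)e^{2it\omega}\big)_{j\le n}\in L^2(\mathbb R;\mathbb C^n).
\]
These functions are orthogonal, as for Clark bases \cite{cl}. Indeed, if $t\ne\tilde t$, then \eqref{e:end} and the unitarity of $\mathcal S(E)$ give
\[
\langle h,\tilde h\rangle=\frac{\langle a,\tilde a\rangle-\langle b,\tilde b\rangle}{2i(t-\tilde t)}=0 .
\]
If $t=\tilde t$ we use \eqref{e:had}, which also gives $\|h\|^2=|\lambda_\alpha'(t)|/4$.

Let $j<n$, so that $\xi_j\ge1/\tau$. Consider the function with $j$th component $\tau1_{[0,1/\tau]}(\omega)e^{2it_0\omega}$ and other components zero. Its squared norm is $\tau$, and its inner product with $h$ has modulus at least $|b_j|/2$. By Bessel's inequality,
\[
\sum_{(\alpha,t)}|b_j|^2/|\lambda_\alpha'(t)|\le\tau .
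\]
Put $\mu(u)=\sum_{j<n}|b_j|^2/\xi_j$, and note that $\sum_{j<n}\xi_j^{-1}\le2$ by \eqref{e:gaps}. Changing variables from $t$ to $E$ on each branch gives
\[
\int_J\sum_{\lambda_\alpha(t)\in I}\mu(u^\alpha(t))\,dt\le2\tau|I| .
\]
So outside a set of the stated measure, every $u=u^\alpha(t)$ with eigenvalue in $I$ has $\mu(u)\le\epsilon^2$.

For such $u$ we have $\sum_{j<n}\|u_j\|_{L^2(0,t)}^2\le C\epsilon^2$. The component $u_n$ is a bounded multiple of $\cos\xi_n(t-x)$ or $\sin\xi_n(t-x)$, according to the sign of $\varsigma$. Since $|\xi_n-m\pi/2t|\le Cp$, the function $u_n\phi_n$ is within $Cp$ of $\mathbb C\psi$. Also $e_n\le Cm^2$, so \eqref{e:upper} gives
\[
\|u\|_*^2\le C\big(\mu(u)+m^2n^{-3/2}\big)\le C\epsilon^2 .
\]
Thus $u$ is within $C\epsilon$ of $\mathbb C\psi$. For $\epsilon$ small, two orthonormal functions cannot both have this property.
\end{proof}

\begin{lem}\label{l:exist}
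For $t\in J$ outside a set of measure at most $C\Gamma\tau/p$, the operator $\widetilde P_t$ has an eigenvalue within $p/2$ of $E_0$.
\end{lem}

\begin{proof}
Take $z=E_0$. Solve $b=\mathcal S(E_0)a$ with $a_n=1$ and with \eqref{e:end} for $j<n$, and put $r(t)=b_n$. For $\im t>0$ this has a unique solution, because $|e^{2it\xi_j}|<1$. The determinant of the system is entire in $t$, so there is also a unique solution for real $t$ outside a discrete set. We have
\[
1-|r|^2=|b_<|^2-|a_<|^2 .
\]
Thus $r$ is holomorphic with $|r|\le1$ in the upper half plane, and $|r|=1$ on the real line.

At $t=t_0+i\tau$ we have $|a_<|\le e^{-2}|b_<|$, so $|a_<|^2+|b_<|^2\le C|1+r|$. Since $u_n(0)=\xi_n^{-1/2}(1+r)$, the estimate \eqref{e:upper} gives $|1+r|^2\le C(\theta|1+r|+\theta^2)$. Hence $|1+r(t_0+i\tau)|\le C\theta$.

For $\delta>0$, the function $\re\frac{1+r}{1+r+\delta}$ is harmonic and takes values in $[0,1]$. It is at most $C\theta/\delta$ at $t_0+i\tau$, and at least $1/4$ wherever $|1+r|\ge\delta$. By the Poisson formula, $|1+r|<\delta$ on $J$ outside a set of measure $C\theta\tau/\delta$.

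For such $t$, put $\nu=1-\varsigma e^{2it\xi_n}r$. Since $\varsigma e^{2it_0\xi_n}=-1$, we have $|\nu|\le\delta+C\theta$. The function
\[
\hat u=u-\nu\chi(x)\xi_n^{-1/2}e^{-i\xi_nx}\phi_n(y)
\]
satisfies all the boundary conditions at $x=t$. For $\nu$ small it has $\|\hat u\|\ge cm^{-1/2}$, while $\|(\widetilde P_t-E_0)\hat u\|\le Cm^{1/2}|\nu|$. So $E_0$ is within $C(m\delta+\Gamma)$ of the spectrum. Now take $\delta$ to be a small multiple of $p/m$.
\end{proof}

The two exceptional sets have total measure at most $C\tau\Gamma^{1/2}/\epsilon$. Let $t$ lie outside both. By \eqref{e:flat}, $P_t$ has an eigenvalue $\lambda$ within $Ce^{-c\sqrt n}$ of that of $\widetilde P_t$, and so $|\lambda-\beta^0_{m,n}(t)|\le p$.

Let $\varphi$ be any corresponding normalized eigenfunction of $P_t$. The rest of the spectrum of $\widetilde P_t$ is at distance at least $p\ge n^{-1/2}$ from $\lambda$. So by \eqref{e:flat}, $\varphi^\flat$ is within $Cn^{1/2}e^{-c\sqrt n}\le\epsilon$ of a multiple of the eigenfunction of $\widetilde P_t$. Hence $\varphi$ is within $C\epsilon$ of $\mathbb C\psi$, and in particular $\lambda$ is simple. Reflecting across $x=t$ and summing over the intervals $J$ proves part (1).

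\subsection{Analysis when $m\ge n^{1/4}$}

Here we prove part (2), which is trivial for $m<n^{1/4}$. We take $n$ large depending on $L$. If an eigenfunction satisfies \eqref{e:real}, then so does its normalized even or odd part. So we may fix $\varsigma$ and work with $P_t$.

The predicted energy moves by about $\Gamma\ge1$ as $t$ crosses $J$, so we must average along it. Define $\vartheta>0$ by $\sigma_n^2+\vartheta^2/t_0^2=\beta_{m,n}(t_0)$, so that $\vartheta=m\pi/2+O(L)$. Put
\[
z(t)=\sigma_n^2+\frac{(\vartheta+i/m)^2}{t^2},\qquad t\in Q=\{|\re t-t_0|\le\tau,\ 0\le\im t\le2\tau\}.
\]
The hypotheses on $\beta_{m,n}$ give $|z(t)-\beta_{m,n}(t)|\le C_L$ for $t\in J$.

On $Q$ we have
\[
t\xi_n=\vartheta+i/m,\qquad|\xi_n|\asymp m,\qquad\eta_+\le C,\qquad\eta_-\le Cm^2\im t,
\]
and $\eta\asymp1$ when $t$ is real. If $c_0$ is small, then $z(t)$ is admissible and $|z(t)-\sigma_n^2|\le c_*n$. This is where we need Theorem \ref{t:cap} for $\eta<0$.

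For $j<n$ put $g_j=|\xi_j|\im t+\eta_+/|\xi_j|$, which is positive on $Q$. Using \eqref{e:gaps} and $m\le c_0n^{1/2}$, with $c_0$ small, we find
\[
\im(t\xi_j)=\im t\,\re\xi_j+\frac{\eta\re t}{2\re\xi_j}\ge cg_j,\qquad\epsilon_j\le Cn^{-1/2}\min(1,g_j).
\]
Similarly $\epsilon_n\le C(\tau+m^{-2})\le1/m$. So if $u\in\mathcal V_{z(t)}$ satisfies \eqref{e:end} for $j<n$, then \eqref{e:flux} gives
\begin{equation}\label{e:diss}
c\sum_{j<n}\min(1,g_j)|b_j|^2\le(1+1/m)|a_n|^2-(1-1/m)|b_n|^2 .
\end{equation}
In particular $a_n=0$ forces $u=0$. Hence there is a unique such $u$ with $a_n=1$, and it depends holomorphically on $t\in Q$.

Put $\rho=\varsigma e^{2it\xi_n}b_n$, so that $|\rho|^2=e^{-4/m}|b_n|^2$. By \eqref{e:diss},
\begin{equation}\label{e:rho}
1-|\rho|^2\ge c/m+c\sum_{j<n}\min(1,g_j)|b_j|^2 .
\end{equation}
Thus the function
\[
H=\re\frac{1+\rho}{1-\rho}=\frac{1-|\rho|^2}{|1-\rho|^2}
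\]
is positive and harmonic on $Q$.

At the center $t_0+i\tau$ of $Q$ we have $g_j\ge1$ for all $j<n$. Moreover \eqref{e:leak} gives $|b_<|^2\ge cn^{-1/2}e_n\ge c\theta$. So $H\le C/\theta$ there. The harmonic measure of $Q$, seen from its center, has density at least $c/\tau$ on $J$. Therefore
\begin{equation}\label{e:H}
\int_JH\,dt\le C\tau/\theta .
\end{equation}

It remains to show that $H$ is large where $(m,n)$ is realized. Let $t\in J$, and regard $u$ as an element of the Hilbert space of $\widetilde P_t$. It satisfies every boundary condition except the one at $x=t$ in the $n$th channel, where
\[
u_n(t)=\xi_n^{-1/2}e^{-it\xi_n}(1+\varsigma\rho),\qquad u_n'(t)=-i\xi_n^{1/2}e^{-it\xi_n}(1-\varsigma\rho).
\]
Since $|\arg\xi_n|\le Cm^{-2}$, Green's identity and \eqref{e:rho} give
\[
\eta\|u\|^2=-\im u_n'(t)\overline{u_n(t)}\le C(1-|\rho|^2).
\]

Suppose that $\varphi$ is a normalized eigenfunction of $P_t$ satisfying \eqref{e:real}. Then $\varphi_n$ is a cosine or sine in $t-x$, with frequency comparable to $m$ and amplitude at least $1/C_L$. Green's identity for $u$ and $\varphi^\flat$, together with \eqref{e:flat}, gives
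\[
m^{1/2}|1-\rho|\le C_L\big|u_n'(t)\overline{\varphi_n(t)}-u_n(t)\overline{\varphi_n'(t)}\big|\le C_L\big(|\lambda-z(t)|+Ce^{-c\sqrt n}\big)\|u\|\le C_L\|u\| .
\]
Combining the last two displays gives $H(t)\ge m/C_L$. By \eqref{e:H}, the set of such $t\in J$ has measure at most $C_L\tau/(m\theta)=C_L\tau/\Gamma$. Summing over the intervals $J$ proves part (2). \qed

\end{document}
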